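\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{question}{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\hol}{\mathrm{hol}}

\title{\bf Centralizer Rigidity of Ergodic Toral Automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the centralizer of any $C^1$-small perturbation $f$ of an ergodic toral automorphism $A$ is discrete and embeds in the centralizer of $A$. If $f$ is smooth, the two centralizers are virtually isomorphic, and that of $A$ has no rank one factor, then $f$ is smoothly conjugate to $A$. The last condition is necessary.

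This settles the local centralizer rigidity problem on tori. Previous results required a center of dimension at most two. The main tool is a quantitative minimality criterion that holds for a center of any dimension.
\end{abstract}

\section{Introduction}

Throughout the paper $A\in GL(N,\Z)$ has no root of unity among its eigenvalues, so that it acts ergodically on $\T^N=\R^N/\Z^N$. Adler and Palais \cite{AP} showed in 1965 that every homeomorphism commuting with $A$ is affine. These homeomorphisms therefore form a countable group $Z(A)$, which contains
\[
\Delta=\{B\in GL(N,\Z): AB=BA\}
\]
with finite index. We study what happens to this group when $A$ is perturbed.

Let $Z^r(f)$ be the group of $C^r$ diffeomorphisms that commute with $f$. For a $C^1$-generic $f$ it consists of the powers of $f$ \cite{BCW}. Damjanovi\'c, Wilkinson and Xu \cite{DWX} found that, near certain algebraic systems, a large centralizer forces $f$ to have a rigid smooth structure. Together with Wu, they proposed a program of local centralizer rigidity for all affine maps with the Kolmogorov property \cite{DWWX}; see \cite{DWWX2} for the unperturbed maps. On tori these maps are the ergodic automorphisms, up to a change of origin, and the problem takes the following form.

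\begin{question}\label{question}
Let $f$ be a smooth diffeomorphism $C^1$-close to $A$.

(a) Is $Z^\infty(f)$ a Lie group?

(b) Suppose that $Z(A)$ has no rank one factor and that $Z^\infty(f)$ is virtually isomorphic to $Z(A)$. Is $f$ smoothly conjugate to $A$?
\end{question}

Here smooth means $C^\infty$. Two groups are \emph{virtually isomorphic} if they have isomorphic subgroups of finite index. We say that $Z(A)$ has a \emph{rank one factor} if a finite index subgroup of $\Delta$ preserves a rational subspace $W\neq\R^N$ and acts on $\R^N/W$ through a cyclic group.

The difficulty depends on the splitting $\R^N=E^s\oplus E^c\oplus E^u$ given by the eigenvalues inside, on and outside the unit circle. When $E^c=0$, structural stability answers (a), and abelian actions of higher rank containing $f$ are covered by the global rigidity theorem of Rodriguez Hertz and Wang \cite{RHW}.

When $E^c\ne0$, a perturbation need not be conjugate to $A$, even topologically. Local rigidity of higher rank actions \cite{DK} does not apply, since $f$ is the only element of its centralizer known to be close to a linear map. Accessibility, which is what controls the centralizer in \cite{DWX}, fails for $A$.

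The known results concern $\dim E^c=2$ and volume preserving $f$. For irreducible $A$, Sandfeldt \cite{Sa} bounded the rank of the centralizer and proved smooth conjugacy when the bound is attained. Petkovi\'c \cite{Pe} allowed reducible $A$ and computed the centralizer of the non accessible perturbations that are $C^{22}$-close to $A$. These works rest on the study of accessibility classes by Rodriguez Hertz \cite{RH} and on its extension to reducible $A$ by Argentieri and Ulliana \cite{AU}. Both use the topology of the plane in an essential way.

We answer Question \ref{question} for every $A$, without assuming that $f$ preserves volume. In the following statements $\U$ is a sufficiently small neighborhood of $A$ in $\mathrm{Diff}^1(\T^N)$.

\begin{theorem}\label{embedding}
For every $f\in\U$ the group $Z^1(f)$ is discrete in the $C^0$ topology. There is an injective homomorphism $Z^1(f)\to Z(A)$ that preserves the action on homology.
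\end{theorem}

\begin{theorem}\label{rigidity}
Let $f\in\U$ be smooth, with $Z^\infty(f)$ virtually isomorphic to $Z(A)$. Then $f$ is topologically conjugate to $A$. If $Z(A)$ has no rank one factor, the conjugacy is a smooth diffeomorphism.

Conversely, if $Z(A)$ has a rank one factor, there are such maps $f$, arbitrarily $C^\infty$-close to $A$, that are not smoothly conjugate to $A$.
\end{theorem}

Rank one factors can be read off the Jordan form of $A$ (Lemma \ref{linear}). In the irreducible case much less than the full centralizer is needed. We call the action of a map on $H_1(\T^N)$ its \emph{linear part}.

\begin{corollary}\label{irreducible}
Suppose that $A$ has irreducible characteristic polynomial and $E^c\neq0$, and let $f\in\U$ be smooth. Then $Z^\infty(f)$ is virtually $\Z^r$ for some $r$. If one of its elements has hyperbolic linear part, then $f$ is smoothly conjugate to $A$. This is the case whenever $r>\dim E^u$.
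\end{corollary}

For instance, for a Salem polynomial of any degree, either $Z^\infty(f)$ is virtually cyclic or $f$ is smoothly conjugate to $A$.

For general $A$ we do not determine which subgroups of infinite index in $Z(A)$ occur in Theorem \ref{embedding}. Nor do we treat homogeneous spaces other than tori.

\section{Background and Organization}

\subsection{Lifts and Invariant Foliations}\label{lifts}

Given $\varepsilon>0$, choose a Euclidean norm that makes the splitting orthogonal and satisfies
\[
\|A|_{E^s}\|,\ \|A^{-1}|_{E^u}\|<\lambda<1,\qquad \|A^{\pm1}|_{E^c}\|<e^{\varepsilon}.
\]
The number $\lambda$ does not depend on $\varepsilon$, and $\varepsilon$ is much smaller than $|\log\lambda|$. A map $f\in\U$ has a lift $F$ such that $F-A$ is periodic and $C^1$-small. Since $I-A$ is invertible, the contraction principle shows that $F$ has a unique fixed point $o\in\R^N$. We may also assume that $|\det Df|\le e^\varepsilon$.

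We use the following consequences of the graph transform; see \cite{HPS} and \cite[Section 2]{RH}. For $*=s,u,c,cs,cu$ there is a foliation $W^*$ of $\R^N$, invariant under $F$ and $\Z^N$. Its leaves are graphs over $E^*$ of $C^1$ maps with small Lipschitz constant, and they vary continuously. They are given by
\begin{align*}
W^s(x)&=\{y:|F^kx-F^ky|=O(\lambda^k)\text{ as }k\to+\infty\},\\
W^{cs}(x)&=\{y:|F^kx-F^ky|=O(e^{\varepsilon k})\text{ as }k\to+\infty\},
\end{align*}
by the same formulas with $F^{-1}$ for $W^u$ and $W^{cu}$, and by $W^c(x)=W^{cs}(x)\cap W^{cu}(x)$. The map $F$ is $\lambda$-Lipschitz on stable leaves, $F^{-1}$ is $\lambda$-Lipschitz on unstable leaves, and $F^{\pm1}$ is $e^\varepsilon$-Lipschitz on center leaves. For $v\in E^u$ we let $\sigma(x,v)$ be the point of $W^u(x)$ whose unstable component is $x^u+v$.

If $x'\in W^u(x)$, sliding along unstable leaves defines a homeomorphism $W^c(x)\to W^c(x')$, called a \emph{holonomy}. The same holds for stable leaves. For any $y,z$ the intersections
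\[
y_1=W^s(y)\cap W^{cu}(z),\qquad \pi_z(y)=W^u(y_1)\cap W^c(z)
\]
are single points. They depend continuously on $(y,z)$ and lie within $C|y-z|$ of $z$. Here and below, $C$ denotes a constant that may depend on $f$.

\subsection{Accessibility}

An \emph{$su$-path} is a finite concatenation of arcs, called \emph{legs}, each contained in a stable or unstable leaf. The \emph{size} of a leg is the distance between its endpoints. The \emph{accessibility class} $AC(x)\subset\R^N$ is the set of endpoints of $su$-paths that start at $x$. A union of classes is called \emph{saturated}.

Every class meets every center leaf, because $\pi_z(y)\in AC(y)$. We say that $f$ is \emph{jointly integrable} if all these intersections are single points.

\subsection{Plan of Proof and Structure of the Paper}

The key result of \cite{AU} states that, if $\dim E^c=2$ and $f$ preserves volume, then the torus contains no proper nonempty closed invariant saturated set. We need the following version, in which these hypotheses are removed and the conclusion is quantitative.

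\begin{theorem}\label{minimality}
There is $b\geq1$, depending only on $A$, such that the following holds for every $f\in\U$ and all sufficiently small $\rho>0$. For any $x,y\in\R^N$ there is an $su$-path from a point of $x+\Z^N$ to a point of $W^c(y)\cap B(y,\rho)$, with at most $2N+2$ legs, each of size at most $\rho^{-b}$.

In particular, every accessibility class has dense projection to $\T^N$.
\end{theorem}

We keep the three steps of \cite{AU}, which develop those of \cite{RH}. In those papers a pigeonhole argument on volume produces an integer translation that preserves a component of a saturated open set. Irreducibility on a suitable rational subspace turns this translation into a lattice. Finally, translates of a few paths are assembled into a large loop, which gives a topological contradiction.

The invariance of a component is a statement about homology in degree zero. To reach all degrees, we apply the pigeonhole principle to a vector space of chain maps instead of to volume. The large loop is then replaced by the fundamental cycle of a finite cover of $\T^N$. Homology is treated as a module over the deck group, as in \cite{DF}.

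Theorem \ref{embedding} follows quickly from the density of the classes. The polynomial bound is used to prove the next statement, which extends results of \cite{RH} and \cite{Pe} for $\dim E^c=2$. Its proof does not use KAM theory.

\begin{theorem}\label{conjugacy}
For a smooth $f\in\U$ the following are equivalent:
\begin{enumerate}
\item $f$ commutes with a homeomorphism whose linear part is hyperbolic;
\item $f$ is jointly integrable;
\item $f$ is topologically conjugate to $A$.
\end{enumerate}
In this case there is a homeomorphism $H$ homotopic to the identity, with $Hf=AH$, such that $H^{-1}$ has bounded derivatives of every order along $E^c$.
\end{theorem}

To obtain Theorem \ref{rigidity} it then remains to prove smoothness along $E^s$ and $E^u$, which we do with normal forms.

Sections \ref{geometric} and \ref{algebraic} contain the preliminaries. Theorem \ref{minimality} is proved in Section \ref{proofmin}, and the other results in Section \ref{proofrig}. A lemma on arithmetic groups is left to the appendix.

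\section{Geometric Preliminaries}\label{geometric}

\subsection{Long Holonomies}

Center leaves stay at bounded distance from affine subspaces:
\begin{equation}\label{flat}
|(x-y)^s|+|(x-y)^u|\le C\qquad\text{for } y\in W^c(x).
\end{equation}
Indeed, $d_k=(F^kx-F^ky)^u$ satisfies $d_{k+1}=Ad_k+O(1)$ and $d_k=O(e^{\varepsilon k})$. Hence $d_0=A^{-k}d_k+O(1)$ is bounded. The stable component is treated in the same way.

We use the projection to $E^c$ as a coordinate on each center leaf.

\begin{lemma}\label{holonomy}
Let $\beta>0$. If $\varepsilon$ is small enough, the following holds for $f\in\U$. Let $L\ge1$ and $x'\in W^u(x)$ with $|x-x'|\le L$, and let $\hol:W^c(x)\to W^c(x')$ be the holonomy. Then:
\begin{enumerate}
\item $|(x'-x)^{cs}|\le CL^\beta$;
\item $|\hol(y)-x'|\le CL^\beta|y-x|^{1-\beta}$ for $y\in W^c(x)$ with $|y-x|\le1$;
\item if $f$ is smooth, the first and second derivatives of $\hol$ are bounded by $CL^\beta$.
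\end{enumerate}
If $f$ is smooth and the derivative of $f^k$ along $W^c$ grows at most polynomially in $|k|$, then the bound in 3 holds for derivatives of any order and for any $\beta>0$, with $C$ depending on both. The analogous statements hold for stable legs.
\end{lemma}

\begin{proof}
1. Put $d_k=(F^{-k}x'-F^{-k}x)^{cs}$, so that $d_{k-1}=Ad_k+O(1)$. For the least $k$ with $\lambda^kL\le1$ we have $|d_k|\le1$. Hence $|d_0|\le Ce^{\varepsilon k}\le CL^\beta$.

2. If $a\in W^c(z)$ and $a'\in W^u(z)$, then $|a-z|\le2|a-a'|$, because the two leaves are almost orthogonal graphs. Apply this to $z=F^{-k}\hol(y)$, $a=F^{-k}x'$ and $a'=F^{-k}y$. We get
\[
|\hol(y)-x'|\le 2e^{\varepsilon k}\big(\lambda^kL+e^{\varepsilon k}|y-x|\big).
\]
Now take the least $k\ge0$ with $\lambda^kL\le|y-x|$.

3. We use the following regularity theorem \cite{HPS,PSW}. Suppose that $f$ is smooth and that the center derivative of $f^k$ is $O(e^{\varepsilon|k|})$, with $\varepsilon$ small in terms of $r$ and $\lambda$. Then the center leaves, and the holonomies along legs of size at most $1$, are uniformly $C^r$.

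By the chain rule, the derivatives of order at most $r$ of $F^{\pm k}$ along center leaves are then $O(e^{C_r\varepsilon k})$, where $C_r$ depends only on $r$. By \eqref{flat}, each $y\in W^c(x)$ is joined to $\hol(y)$ by a leg of size at most $CL$. So $\hol=F^k\circ\hol_0\circ F^{-k}$, where $k=\log L/|\log\lambda|+O(1)$ and the legs of $\hol_0$ have size at most $1$. Taking $r=2$ proves 3.

Under polynomial growth the same argument applies with every $r$ and arbitrarily small $\varepsilon$.
\end{proof}

Below we impose finitely many upper bounds on $\beta$, all depending only on $A$. They determine $\varepsilon$, then the norm, and then $\U$.

\subsection{Normal Forms}

If $f\in\U$ is smooth, its derivative along $W^u$ has narrow band spectrum. The theory of non-stationary normal forms \cite{GK,Gu,KS} then gives the following statement, in which $T_yW^u$ is identified with $E^u$ by projection.

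\begin{proposition}\label{normal}
There are $d\geq1$ and a $\Z^N$-periodic family of smooth diffeomorphisms $\cN_y:W^u(y)\to E^u$ with the following properties.
\begin{enumerate}
\item $\cN_y^{-1}$ depends continuously on $y$, in the $C^\infty$ topology on compact sets.
\item If $g$ is a lift of an element of $Z^\infty(f)$ and $y'\in W^u(gy)$, then $\cN_{y'}\circ g\circ\cN_y^{-1}$ is a polynomial map of degree at most $d$.
\end{enumerate}
The same holds for $W^s$.
\end{proposition}

Property 2 combines the statement on commuting maps, where $y'=gy$, with the result of \cite{KS} that two charts on the same leaf differ by a polynomial map of bounded degree.

\section{Algebraic Preliminaries}\label{algebraic}

By a \emph{factor} we mean a monic irreducible factor over $\Q$ of the characteristic polynomial of $A$. By Kronecker's theorem, every factor has a root of modulus greater than $1$.

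\subsection{Integer Vectors Near the Unstable Space}

As in \cite{AU}, irreducibility is used to pass from one integer vector to a lattice. We apply it to all the factors at once.

\begin{lemma}\label{basis}
There is $b_0=b_0(A)$ such that, for every large $J$, there are linearly independent $n_1,\dots,n_N\in\Z^N$ with $|n_j^{cs}|\le 1/J$ and $|n_j|\le J^{b_0}$.
\end{lemma}

\begin{proof}
Let $p$ be a factor. Evaluation at the roots of modulus at most $1$ maps the lattice $\Z[x]/(p)$ to a real vector space of dimension less than $\deg p$. So there are nonzero elements $q_p\in\Z[x]/(p)$ that are arbitrarily small at all these roots. Since $p$ is irreducible, $q_p$ vanishes at no root of $p$.

Put $q=\sum_pq_p\prod_{p'\ne p}p'$, where $p$ and $p'$ run over the distinct factors. For suitable $q_p$, the integer matrix $q(A)$ is nonsingular and has spectral radius less than $1$ on $E^{cs}$. Take the columns of $q(A)^k$, where $k$ is the integer part of a large fixed multiple of $\log J$.
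\end{proof}

In particular, an integer linear form that vanishes on $E^u$ vanishes on all the $n_j$ for large $J$, and so is zero. Thus $E^u$ has dense projection to $\T^N$.

\subsection{The Linear Centralizer}

For a factor $p$ put $K_p=\Q[x]/(p)$ and $V_p=\ker p(A)^N\subset\Q^N$. The \emph{rank} of $p$ is the rank of the group of units of $K_p$. It is at least $1$, since $x$ is a unit of infinite order.

The field $K_p$ acts on $V_p$ through the semisimple part of $A$. Extending by the identity on the other $V_{p'}$, we regard a finite index group of units $U_p$ as a subgroup of $\Delta$. By a \emph{root space} we mean the real generalized eigenspace of a real eigenvalue or of a conjugate pair. On a root space of $p$, the group $U_p$ acts by real or complex scalars, through the corresponding embedding of $K_p$.

The $\Q[A]$-module $V_p$ is a direct sum of \emph{blocks} $\Q[x]/(p^e)$. We call $p$ \emph{exceptional} if it has rank one and exactly one block has the maximal exponent $e$.

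A subgroup $\Gamma\subset\Delta$ is \emph{large} if every root space $E$ contained in $E^s$ or $E^u$ has the following property. If $G$ is the identity component of the closure of $\Gamma|_E$ in $GL(E)$, then the vectors $w-\gamma w$, with $w\in E$ and $\gamma\in G$, span $E$. Passing to a finite index subgroup of $\Gamma$ does not change $G$.

\begin{lemma}\label{linear}
\begin{enumerate}
\item $\Delta$ contains a hyperbolic matrix.
\item $Z(A)$ has a rank one factor if and only if some $p$ is exceptional.
\item If no $p$ is exceptional, then $\Delta$ is large.
\item If the characteristic polynomial is irreducible, every subgroup of $\Delta$ of rank at least $2$ is large.
\end{enumerate}
\end{lemma}

\begin{proof}
1. By Dirichlet's unit theorem, each $U_p$ contains a unit with no conjugate of modulus $1$. Take the product of these units.

For the next two items we need an observation. If $p$ has rank one and is not exceptional, then each block of $V_p$ is a quotient of a different block. Therefore
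\begin{equation}\label{square}
\begin{gathered}
V_p\text{ is spanned by images of integer matrices }X\\
\text{such that } XA=AX \text{ and } X^2=0.
\end{gathered}
\end{equation}

2. Let $p$ be exceptional. Put $X_0=q(A)$, where $q$ is the minimal polynomial of $A$ divided by $p$. Then $\Q^N/\ker X_0\cong\operatorname{Im}X_0$ has dimension one over $K_p$, and $\Delta$ acts on it by units. This is a rank one factor.

Conversely, assume that no $p$ is exceptional, and let a finite index subgroup $\Gamma$ act on $\Q^N/W$ through a cyclic group. If $p$ has rank at least $2$, some $\gamma\ne I$ in $U_p\cap\Gamma$ acts trivially on the quotient. Hence $V_p=(\gamma-I)V_p\subset W$. Since $\Gamma$ contains a power of $A$, the cyclic group has no nontrivial unipotent element. For $X$ as in \eqref{square}, $\Gamma$ contains some $I+mX$ with $m\neq0$, so $\operatorname{Im}X\subset W$. Thus $W=\Q^N$.

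3 and 4. A subgroup of $\mathbb C^\times$ of rank at least $2$ is not discrete. So if $E$ is a root space of $p$ and $\Gamma$ contains a group of units of $K_p$ of rank at least $2$, then $G$ contains a scalar different from $1$. This proves 4, and it proves 3 for the factors of rank at least $2$.

Let $p$ have rank one and let $X$ be as in \eqref{square}. Then $I+\Z[A]X$ is a subgroup of $\Delta$. For every $k\in\Z$, the additive group $\Z[A]X$ is generated by $A^{k+j}X$, $0\le j<N$. For a suitable $k$, these generators are arbitrarily small on $E$. Hence the closure of $\Z[A]X|_E$ is connected, and $(I+X)|_E\in G$. By \eqref{square}, the spaces $X(E)$ span $E$.
\end{proof}

The next lemma is proved in Appendix \ref{appendix}.

\begin{lemma}\label{index}
A subgroup of $Z(A)$ that is virtually isomorphic to $Z(A)$ has finite index.
\end{lemma}

\section{Proof of the Minimality Criterion}\label{proofmin}

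Fix $x\in\R^N$ and a small number $\delta=2^{-l}$. We triangulate $\R^N$ by scaling a fixed $\Z^N$-periodic triangulation by $\delta$. All chains and homology groups have coefficients in $\mathbb F_2$. Set
\[
J=\delta^{-4N},\qquad L=J^{b_0+2},\qquad r_i=\delta^{1-\frac{i+1}{2N+4}}\quad(0\le i\le N).
\]
We require $\beta\,(4N(b_0+2)+1)<1/(2N+4)$. For small $\delta$ this gives
\begin{equation}\label{scales}
CL^\beta r_i^{1-\beta}<r_{i+1},\qquad 1+CL^\beta<\tfrac12\delta^{-1}.
\end{equation}

Let $X_0=x+\Z^N$. Let $X_{i+1}$ be the set of points reached from $X_i$ by a stable leg followed by an unstable leg, both of size at most $L$ and possibly trivial. Let $K_i$ be the union of the closed simplices that meet the $r_i$-neighborhood of $X_i$. The complexes $K_0\subset\dots\subset K_N$ are $\Z^N$-invariant, and $K_i$ lies within $2r_i$ of $X_i$. Our goal is to prove that $K_N=\R^N$.

\subsection{The Homology of the Sets $K_i$}

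\begin{lemma}\label{slide}
If $i<N$, $z\in K_i$ and $v\in E^u$ with $|v|\le J^{b_0+1}$, then $\sigma(z,v)\in K_{i+1}$.
\end{lemma}

\begin{proof}
Take $y\in X_i$ with $|y-z|\le2r_i$. The points $y_1=W^s(y)\cap W^{cu}(z)$ and $\pi_z(y)$ lie within $Cr_i$ of $z$. Let $y'$ be the image of $\pi_z(y)$ under the holonomy $W^c(z)\to W^c(\sigma(z,v))$. By Lemma \ref{holonomy} and \eqref{scales}, $|y'-\sigma(z,v)|<r_{i+1}$. Moreover $y'\in W^u(y_1)$ and $|y'-y_1|\le2|v|+1\le L$. So $y'\in X_{i+1}$.
\end{proof}

\begin{lemma}\label{pigeonhole}
There is an integer $m\ge1$ such that, for every $i<N$, each cycle of $K_i$ is homologous in $K_{i+1}$ to all of its translates by $m\Z^N$.
\end{lemma}

\begin{proof}
Fix $i$ and let $n$ be one of the vectors of Lemma \ref{basis}. For $0\le k\le J$ define
\[
\psi_k:K_i\to K_{i+1},\qquad \psi_k(z)=\sigma(z,kn^u)-kn.
\]
By Lemma \ref{slide}, this map is well defined and is homotopic in $K_{i+1}$ to the translation by $-kn$. It commutes with integer translations. Since $|kn^{cs}|\le1$, Lemma \ref{holonomy} and \eqref{scales} give $|\psi_k(z)-z|<\frac12\delta^{-1}$.

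Subdivide $K_i$ until $\psi_k$ has a simplicial approximation, and choose the approximation equivariantly. Composing it with the subdivision operator gives an equivariant chain map
\[
\Psi_k:C_*(K_i)\to C_*(K_{i+1})
\]
between the chain complexes of the original triangulation. It induces $(\psi_k)_*$, and it sends each simplex to a chain supported within $\delta^{-1}$ of that simplex.

There are $O(\delta^{-N})$ orbits of simplices, and there are $O(\delta^{-2N})$ simplices within $\delta^{-1}$ of a given one. So all the $\Psi_k$ lie in one vector space of dimension $O(\delta^{-3N})$, which is less than $J$. Hence there is a nontrivial relation $\sum_ka_k\Psi_k=0$.

Let $M$ be the image of $H_*(K_i)$ in $H_*(K_{i+1})$. It is invariant under $\Z^N$. If $t$ denotes the translation by $-n$, the relation says that $P(t)=\sum a_kt^k$ annihilates $M$. Since $t$ is invertible, we may assume that $P(0)\ne0$. Over $\mathbb F_2$, such a polynomial divides $t^j-1$ for some $j\geq1$. So $jn$ acts trivially on $M$.

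Applying this to $n_1,\dots,n_N$ and to all $i<N$, we obtain a finite index subgroup of $\Z^N$ with the required property.
\end{proof}

We will not need any bound on $m$.

\subsection{Conclusion of the Proof}

For an integer $q\ge1$, let $D^q_*$ be the cellular chain complex of the decomposition of $\R^N$ into cubes with vertices in $q\Z^N$. If $q$ divides $q'$, subdivision makes $D^{q'}_*$ a subcomplex of $D^q_*$.

We claim that for $0\le i\le N$ there are an integer $q_i$ and a $q_i\Z^N$-equivariant chain map
\[
\phi_i:D^{q_i}_{\le i}\to C_*(K_i)
\]
that sends vertices to vertices. For $i=0$, take $q_0=1$ and the orbit of any vertex of $K_0$.

Given $\phi_i$ with $i<N$, put $q_{i+1}=2mq_i$. An $(i+1)$-dimensional cube $Q$ of side $q_{i+1}$ is the sum of $2^{i+1}$ translates, by elements of $mq_i\Z^N$, of a cube $Q'$ of side $mq_i$. Hence $\phi_i(\partial Q)$ is the sum of an even number of translates of the cycle $\phi_i(\partial Q')$. By Lemma \ref{pigeonhole}, it bounds a chain of $K_{i+1}$. For one cube $Q$ in each $q_{i+1}\Z^N$-orbit, let $\phi_{i+1}(Q)$ be such a chain, and extend equivariantly. In degrees at most $i$, let $\phi_{i+1}$ be the restriction of $\phi_i$. This proves the claim.

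Put $\Lambda=q_N\Z^N$. Both $D_*^{q_N}$ and $C_*(\R^N)$ are free resolutions of $\mathbb F_2$ over $\mathbb F_2[\Lambda]$, and $\phi_N$ preserves the augmentation. So $\phi_N$, viewed as a map into $C_*(\R^N)$, is an equivariant chain homotopy equivalence. In particular it induces an isomorphism on $H_N(\R^N/\Lambda)$. The fundamental cycle of $\R^N/\Lambda$ is therefore supported in $K_N/\Lambda$. This cycle contains every $N$-simplex, so $K_N=\R^N$.

Thus any $y\in\R^N$ lies within $2r_N$ of some $y'\in X_N$. Two more short legs join $y'$ to $\pi_y(y')\in W^c(y)$, which is within $Cr_N<\delta^{1/2}$ of $y$. Given $\rho$, choose $\delta\in(\rho^2/2,\rho^2]$. Then $L\le\rho^{-b}$ with $b=9N(b_0+2)$. No smallness condition on $\delta$ involved $x$ or $y$, so Theorem \ref{minimality} is proved. \qed

\section{Proof of Centralizer Rigidity}\label{proofrig}

\subsection{The Embedding}\label{embed}

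We prove Theorem \ref{embedding}. Let $g$ be a homeomorphism commuting with $f$, let $\tilde g$ be a lift, and let $B\in\Delta$ be its linear part. Then $\tilde gF=F\tilde g+n$ for some $n\in\Z^N$. Define
\[
\bar g(x)=Bx+(I-A)^{-1}n.
\]
Adding $k\in\Z^N$ to $\tilde g$ adds $(I-A)k$ to $n$. So $\bar g$ is a well defined map of $\T^N$, and it commutes with $A$. The vector associated with $\tilde g_1\tilde g_2$ is $n_1+B_1n_2$, so $g\mapsto\bar g$ is a homomorphism to $Z(A)$. Note that $\bar g$ fixes $0\in\T^N$ exactly when $g$ has a lift that commutes with $F$.

Let $g\in Z^1(f)$ lie in the kernel, and let $\tilde g$ be the lift commuting with $F$. Then $\tilde g(o)=o$. Since $\tilde g$ is bi-Lipschitz, the formulas of Section \ref{lifts} show that it preserves $W^s$ and $W^u$. Since $\tilde g-\mathrm{id}$ is bounded, the orbits of $y$ and $\tilde g(y)$ stay at bounded distance, so $\tilde g(y)\in W^c(y)$ for every $y$.

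We now argue as is done for accessible maps in \cite{DWX}. If $\tilde g(x)=x$ and $y\in W^u(x)$, then $\tilde g(y)\in W^u(y)\cap W^c(y)=\{y\}$. The same holds for $W^s$. So the fixed set of $\tilde g$ is nonempty, closed, periodic and saturated. By Theorem \ref{minimality}, $g=\mathrm{id}$.

Finally, if $g$ is $C^0$-close to the identity, then $B=I$, and $n=0$ for the lift close to the identity. So $g$ lies in the kernel, and $Z^1(f)$ is discrete. \qed

\subsection{The Topological Conjugacy}

We prove Theorem \ref{conjugacy}. Lemma \ref{linear} gives $3\Rightarrow1$. If $E^c=0$, then 2 is trivial and 3 is structural stability. So we assume that $c=\dim E^c>0$.

\begin{proof}[Proof of $1\Rightarrow2$]
Let $g$ commute with $f$ and have hyperbolic linear part $B$. The map $\bar g$ permutes the finitely many fixed points of $A$. After passing to a power of $g$, we may therefore take a lift $\tilde g$ that commutes with $F$.

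By Franks' theorem \cite{Fr}, there is a unique continuous map $H:\R^N\to\R^N$ such that $H-\mathrm{id}$ is periodic and $H\tilde g=BH$. The map $A^{-1}HF$ has the same properties, so $HF=AH$. If $y\in W^s(x)$, then $A^k(Hx-Hy)\to0$ by uniform continuity, and so $Hx-Hy\in E^s$. The same holds for $W^u$. Hence the center component $h=H^c$ is constant on accessibility classes, and $h(x+n)=h(x)+n^c$ for $n\in\Z^N$.

\emph{Step 1: along center leaves, $h$ is H\"older with exponent $\alpha=1-\frac1{2N}$.} Let
\[
\omega(\rho)=\sup\{|h(x)-h(y)|: y\in W^c(x),\ |x-y|\le\rho\}.
\]
This is finite and tends to $0$ with $\rho$. Fix a small $\rho$ and a pair $x,y$ as in the definition, and put $v=h(y)-h(x)$.

Given any $z$, Theorem \ref{minimality} provides a path from some $x+n$ to a point $x'\in W^c(z)$ with $|x'-z|\le\rho^2$, whose legs have size at most $\rho^{-2b}$. Let $z'\in W^c(z)$ be the image of $y+n$ under the holonomy along this path. If $\beta$ is small in terms of $b$ and $N$, at most $2N+2$ applications of Lemma \ref{holonomy} give $|z'-x'|\le\rho^\alpha$. Also $h(z')-h(x')=v$. Therefore
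\[
|z'-z|\le2\rho^\alpha,\qquad |h(z')-h(z)-v|\le\omega(\rho^2).
\]
Repeat the step $z\mapsto z'$ a total of $k=\lfloor\rho^{-\alpha}\rfloor$ times. The total displacement is at most $2$, so $k(|v|-\omega(\rho^2))\le\omega(2)$. Thus $\omega(\rho)\le\omega(\rho^2)+C\rho^\alpha$. Summing over $\rho,\rho^2,\rho^4,\dots$ gives $\omega(\rho)\le C\rho^\alpha$.

\emph{Step 2: a volume count.} Let $O=\{x:AC(x)\cap W^c(x)\ne\{x\}\}$. This set is periodic. It is saturated, because holonomies are injective and preserve classes. It is also open. Indeed, suppose that a path joins $x$ to $x'\in W^c(x)\setminus\{x\}$. For $y$ near $x$, a nearby path joins $y$ to a point $y'$ near $x'$. Then $\pi_y(y')$ is near $x'$, and so it differs from $y$.

Suppose that $O\neq\emptyset$. By Theorem \ref{minimality}, $O=\R^N$. Projecting $su$-paths by $\pi_o$, we see that every point of $W^c(o)$ lies on a nonconstant path in $W^c(o)$ along which $h$ is constant. Identify $W^c(o)$ with $E^c$. The map $h:E^c\to E^c$ is at bounded distance from the identity, so it is onto. Hence $E^c=\bigcup_kY_k$, where $Y_k$ is the set of points whose preimage contains a path in $B(0,k)$ of diameter at least $1/k$.

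Fix $k$ and cover $B(0,k)$ by $O(\rho^{-c})$ cubes of diameter $\rho$. By Step 1, the image of each cube has volume $O(\rho^{c\alpha})$. Each point of $Y_k$ belongs to at least $1/(k\rho)$ of these images. So $Y_k$ has outer measure $O(\rho^{1-c+c\alpha})=O(\rho^{1/2})$. Thus every $Y_k$ is null, a contradiction. Hence $O=\emptyset$, which is joint integrability.
\end{proof}

\begin{proof}[Proof of $2\Rightarrow3$ and of the last assertion]
Identify $W^c(o)$ with $E^c$ and put $T_n(z)=\pi_o(z+n)$, as in \cite{RH}. By joint integrability, $\pi_o$ is constant on classes. So $\pi_o(x+n)=T_n\pi_o(x)$, and $n\mapsto T_n$ is an action of $\Z^N$.

By \eqref{flat}, $T_n$ is a translation followed by two holonomies with legs of size $O(1+|n|)$. Lemma \ref{holonomy} gives, uniformly in $z$,
\begin{equation}\label{Tn}
|T_nz-z-n^c|+\|DT_n(z)\|+\|D^2T_n(z)\|\le C(1+|n|)^\beta.
\end{equation}
By Theorem \ref{minimality}, all orbits are dense. More precisely, for small $\rho$,
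\begin{equation}\label{dense}
|z-z'|\le2\ \Longrightarrow\ |T_mz-z'|\le\rho\ \text{ for some } m\in\Z^N \text{ with } |m|\le C\rho^{-b}.
\end{equation}

We linearize the action by averaging, in the manner of Herman \cite{He}. For an integer $L\geq1$ let
\[
h_L(z)=\frac1{(2L+1)^N}\sum_{n\in[-L,L]^N\cap\Z^N}(T_nz-n^c).
\]
Translating the box by $m$ changes a proportion $O(|m|/L)$ of its elements. So \eqref{Tn} gives
\begin{equation}\label{almost}
|h_L(T_mz)-h_L(z)-m^c|\le C|m|L^{\beta-1}\qquad\text{for } |m|\le L.
\end{equation}
Let $d_L=h_{2L}-h_L$. Its first and second derivatives are $O(L^\beta)$. Apply \eqref{dense} with $\rho=L^{-1/(2b)}$ and then \eqref{almost}. For $|z-z'|\le2$ we obtain
\begin{equation}\label{osc}
|d_L(z)-d_L(z')|\le CL^{\beta-1/2}+CL^{\beta}\rho\le CL^{\beta-1/(2b)}.
\end{equation}
Interpolating with the bound on $D^2d_L$ yields $\|Dd_L\|\le CL^{\beta-1/(4b)}$. We require $\beta<1/(4b)$. Then the maps $h_{2^k}-h_{2^k}(o)$ converge in $C^1$ on compact sets. By \eqref{almost}, the limit $h_\infty$ satisfies $h_\infty T_m=h_\infty+m^c$.

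Put $h=h_\infty\circ\pi_o$. This map is continuous, is constant on classes, vanishes at $o$, and satisfies $h(x+n)=h(x)+n^c$. By Theorem \ref{minimality}, only one map has these properties. The map $A^{-1}hF$ has them, so $hF=Ah$.

Since $h(x)-x^c$ is periodic, $h_\infty$ is proper and onto. By Sard's theorem, its critical set is not all of $E^c$. The critical set is closed and invariant under the $T_m$, so it is empty. Thus $h_\infty$ is a proper local diffeomorphism of $E^c$, and hence a diffeomorphism. It follows that $h$ is a diffeomorphism on every center leaf. Its center derivative and the inverse of that derivative are bounded on a fundamental domain, and so everywhere.

Now define
\[
H(x)=\lim_{k\to\infty}A^k(F^{-k}x)^s+h(x)+\lim_{k\to\infty}A^{-k}(F^kx)^u.
\]
The limits are uniform, $H-\mathrm{id}$ is periodic, and $HF=AH$. If $H(x)=H(y)$, the orbits of $x$ and $y$ stay at bounded distance. Then $y\in W^c(x)$, and $h(x)=h(y)$ gives $x=y$. So $H$ descends to a conjugacy.

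Finally, $hF=Ah$ shows that the center derivative of $f^k$ grows at most polynomially. By the last part of Lemma \ref{holonomy}, for any $r$ and any $\beta'>0$ the derivatives of $d_L$ of order $1,\dots,r$ are $O(L^{\beta'})$. Take $\beta'$ small in terms of $r$ and interpolate with \eqref{osc}. The derivatives of order $1,\dots,r-1$ then decay like a power of $L$. So $h_\infty$ is smooth. For $x$ in a fundamental domain, the restriction of $H^{-1}$ to $x+E^c$ is $h_\infty^{-1}$ followed by two holonomies of bounded size. This gives the bounds on its derivatives.
\end{proof}

\subsection{Smoothness of the Conjugacy}

The use of normal forms together with limits of elements of the action comes from Katok and Spatzier \cite{KSp}. We apply it to finite dimensional spaces of functions. In this way we do not need to know beforehand that the root spaces correspond to smooth submanifolds.

\begin{proposition}\label{smooth}
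Let $f$ and $H$ be as in Theorem \ref{conjugacy}. If the group $\Gamma=\Delta\cap HZ^\infty(f)H^{-1}$ is large, then $H$ is a smooth diffeomorphism.
\end{proposition}

\begin{proof}
Put $\Theta=H^{-1}$. The map $H$ sends $W^u(y)$ into $H(y)+E^u$. It does so surjectively, because $H-\mathrm{id}$ is bounded. So $\Theta(x+E^u)=W^u(\Theta x)$.

\emph{Step 1: smoothness along root spaces.} Let $E\subset E^u$ be a root space, and let $G$ be the identity component of the closure of $\Gamma|_E$. For $x\in\T^N$ define
\[
\theta_x:E\to E^u,\qquad\theta_x(v)=\cN_{\Theta x}\big(\Theta(x+v)\big).
\]
Let $\cF_x\subset C^0(E)$ be the linear span of the components of the maps
\[
v\mapsto\cN_{\Theta(\gamma(x+w))}\big(\Theta(\gamma(x+v))\big),\qquad\gamma\in\Gamma,\ w\in E.
\]
By Proposition \ref{normal}, these components are polynomials of degree at most $d$ in $\theta_x(v)$. So the dimension of $\cF_x$ is bounded; let $D$ be its maximum. From the definition,
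\begin{equation}\label{equiv}
\cF_{x+w}=\{\varphi(\cdot+w):\varphi\in\cF_x\},\qquad
\cF_x=\{\varphi\circ\gamma:\varphi\in\cF_{\gamma x}\}
\end{equation}
for $w\in E$ and $\gamma\in\Gamma$.

Each generator of $\cF_x$ depends continuously on $x$. So $\Omega=\{x:\dim\cF_x=D\}$ is open, and near each point of $\Omega$ the spaces $\cF_x$ have a basis that varies continuously. By \eqref{equiv}, $\Omega$ is invariant under translation by $E$ and under $A\in\Gamma$. Since $A$ is ergodic, $\Omega$ is dense.

A rational point $x$ is fixed by a finite index subgroup of $\Gamma$. The finite dimensional space $\cF_x$ is invariant under this subgroup, and therefore under $G$. By continuity, $\cF_x$ is $G$-invariant for every $x\in\Omega$. Applying this at $x+w$, we see that $\cF_x$ is also invariant under $v\mapsto w+\gamma(v-w)$, for $\gamma\in G$ and $w\in E$. Composing with $\gamma^{-1}$, it is invariant under translation by $w-\gamma w$. As $\Gamma$ is large, $\cF_x$ is invariant under all translations of $E$.

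Let $x\in\Omega$ be rational. Translations define a continuous representation of $E$ on $\cF_x$. Its weights form a finite set of complex linear forms on $E$. This set is invariant under a power of the expanding map $A|_E$, so it equals $\{0\}$. The representation is therefore unipotent, and the elements of $\cF_x$ are polynomials of degree less than $D$. This applies in particular to the components of $\theta_x$.

By density and continuity, $\theta_x$ is a polynomial of degree less than $D$ for every $x\in\T^N$, with bounded coefficients. Since $\Theta(x+v)=\cN_{\Theta x}^{-1}\theta_x(v)$, the map $\Theta$ has bounded derivatives of every order along $E$. The same argument applies to the root spaces in $E^s$.

\emph{Step 2: global smoothness.} By Step 1 and Theorem \ref{conjugacy}, there is a basis $e_1,\dots,e_N$ of $\R^N$ such that $\partial_{e_j}^l\Theta$ is bounded for all $j$ and all $l\geq1$. The Fourier coefficients $a_k$ of $\Theta-\mathrm{id}$ then satisfy $|a_k|\max_j|k\cdot e_j|^l\le C_l$. So they decay faster than any power of $|k|$, and $\Theta$ is smooth.

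\emph{Step 3: invertibility.} Put $\jmath=|\det D\Theta|$. From $\Theta A=f\Theta$ we get $\jmath(Ax)=|\det Df(\Theta x)|\,\jmath(x)$. Suppose that $\jmath(x)=0$, and let $y\in x+E^u$. Then $\jmath(A^{-k}x)=0$ for all $k$. Since $\jmath$ is Lipschitz,
\[
e^{-\varepsilon k}\jmath(y)\le\jmath(A^{-k}y)\le C\lambda^k|x-y|.
\]
So $\jmath$ vanishes on $x+E^u$, which is dense in $\T^N$, and hence everywhere. This contradicts Sard's theorem. Thus $\Theta$ is a diffeomorphism.
\end{proof}

\subsection{Conclusion of the Proofs}

\begin{proof}[Proof of Theorem \ref{rigidity}]
By Theorem \ref{embedding} and Lemma \ref{index}, the linear parts of $Z^\infty(f)$ form a finite index subgroup of $\Delta$. By Lemma \ref{linear}, one of them is hyperbolic. So Theorem \ref{conjugacy} gives a conjugacy $H$. The group $HZ^\infty(f)H^{-1}$ lies in $Z(A)$ and has the same linear parts as $Z^\infty(f)$, so it meets $\Delta$ in a subgroup of finite index. If there is no rank one factor, this subgroup is large by Lemma \ref{linear}. Then $H$ is smooth by Proposition \ref{smooth}.

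For the converse, let $p$ be exceptional, with maximal exponent $e$. Let $X_0$ be the integer matrix from the proof of Lemma \ref{linear}, and put $S=X_0\R^N$. For a small smooth map $\tau:\T^N\to S$ set
\[
f(x)=Ax+\tau(X_0x).
\]
If $B\in\Delta$ is the identity on $S$, then $X_0B=BX_0=X_0$, and so $B$ commutes with $f$. Since $p$ has rank one, these matrices together with $A$ generate a finite index subgroup of $\Delta$. By Theorem \ref{embedding}, $Z^\infty(f)$ is virtually isomorphic to $Z(A)$. It remains to choose $\tau$.

If $e=1$, then $X_0$ is invertible on $S$. Take $\tau(0)=0$ and $\operatorname{tr}(D\tau(0)X_0)\ne0$. Then $Df(0)$ is not similar to $A$, so there is no smooth conjugacy.

If $e\ge2$, then $X_0S=0$, and we use a skew product of the type introduced by de la Llave \cite{Ll}. Take a small nonzero $v\in S\cap E^u$ and $k\in\Z^N$ with $l=X_0^{\top}k\ne0$. Let $\tau(y)=\cos(2\pi k\cdot y)\,v$, and put
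\[
H(x)=x+\sum_{j\ge0}A^{-j-1}\tau(A^jX_0x).
\]
Since $X_0H=X_0$, the map $H$ is a homeomorphism. Since $X_0f=AX_0$, it satisfies $Hf=AH$. The frequencies $\pm(A^\top)^jl$ of this series are distinct. They grow exponentially, because $l$ does not vanish on $E^u$. The coefficients decay at most exponentially, so $H$ is not smooth. By \cite{AP}, any other conjugacy differs from $H$ by an affine map.
\end{proof}

\begin{proof}[Proof of Corollary \ref{irreducible}]
Here $\Delta$ is a group of units of the field $K=\Q[A]$. So $Z^\infty(f)$ is virtually $\Z^r$ by Theorem \ref{embedding}, and its linear parts form a group $\Gamma_0\ni A$ of rank $r$.

Suppose that $\Gamma_0$ contains a hyperbolic matrix. Then $r\ge2$, because $A$ is not hyperbolic. Theorem \ref{conjugacy}, Lemma \ref{linear} and Proposition \ref{smooth} now give a smooth conjugacy.

Suppose instead that it contains none. Then $\Gamma_0$ is the union of the kernels of the homomorphisms $\log|\chi(\cdot)|$, where $\chi$ runs over the finitely many embeddings $K\to\mathbb C$. So one of these homomorphisms vanishes on $\Gamma_0$. Complex conjugation in that embedding induces an automorphism $\iota$ of $K$ with $\iota(\gamma)=\gamma^{-1}$ for all $\gamma\in\Gamma_0$.

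If $|\chi(A)|=1$, then $\chi\iota=\bar\chi$, and so $|\chi|=1$ on $\Gamma_0$. If $|\chi(A)|<1$, then $|\chi\iota(A)|>1$ and $|\chi|=|\chi\iota|^{-1}$ on $\Gamma_0$. So the logarithmic embedding of $\Gamma_0$, which is discrete, lies in a space of dimension at most $\dim E^u$. Hence $r\le\dim E^u$.
\end{proof}

\appendix
\section{Subgroups Isomorphic to the Linear Centralizer}\label{appendix}

We prove Lemma \ref{index}, using three classical facts.
\begin{itemize}
\item Solvable subgroups of $GL(N,\Z)$ are polycyclic (Mal'cev; see \cite{Seg}).
\item A surjective morphism of algebraic groups over $\Q$ maps arithmetic subgroups to arithmetic subgroups \cite{Bo}.
\item Let $K$ be a number field whose ring of integers $\mathcal O$ has infinitely many units, and let $m\ge2$. Then every homomorphism from a finite index subgroup of $SL_m(\mathcal O)$ to $GL_n(\Q)$ agrees, on a subgroup of finite index, with a $\Q$-morphism of $\mathrm{Res}_{K/\Q}SL_m$ \cite{BMS,Se}.
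\end{itemize}

It suffices to show that an injective homomorphism $\phi:\Delta_0\to\Delta$, where $\Delta_0$ has finite index in $\Delta$, has image of finite index.

List the isomorphism types of blocks of $\Q^N$, with fields $K_i$ and multiplicities $m_i$. The algebra of rational matrices commuting with $A$ is the direct sum of its nilpotent radical and of a subalgebra $\prod_iM_{m_i}(K_i)$. Put
\[
\mathbf S=\prod_i\mathrm{Res}_{K_i/\Q}SL_{m_i},\qquad \mathbf P=\prod_i\mathrm{Res}_{K_i/\Q}PGL_{m_i}.
\]
The natural map $\pi:\Delta\to\mathbf P(\Q)$ has arithmetic image. Its kernel $R$ is solvable, hence polycyclic.

Each $K_i$ has infinitely many units. By the third fact, applied to each factor, $\pi\phi$ agrees with a $\Q$-morphism $\mathbf S\to\mathbf P$ on an arithmetic subgroup $S_0\subset\Delta_0$ of $\mathbf S$. The kernel of $\pi\phi$ embeds in $R$, so it is solvable. Hence the morphism kills no $\Q$-simple factor. As the dimensions agree, it is an isogeny. Therefore $\pi\phi(S_0)$ is Zariski dense in $\mathbf P$ and has finite index in $\pi(\Delta)$.

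The group $\pi\phi(R\cap\Delta_0)$ is solvable and is normalized by $\pi\phi(S_0)$. Since $\mathbf P$ is adjoint semisimple, this group is trivial. So $\phi$ embeds $R\cap\Delta_0$ in $R$. The two groups have the same Hirsch length, so the image has finite index in $R$. Together with the previous paragraph, this shows that $\phi(\Delta_0)$ has finite index in $\Delta$. \qed

\end{document}
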